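\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\n{\mathfrak n}
\def\Fp{\mathbb F_p}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\bt{\boxtimes}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tr}{Tr}
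\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The FFRT property of surface singularities]{The FFRT property of surface singularities and representations of local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the two-dimensional complete normal local rings of finite $F$-representation type (FFRT), in every characteristic $p>0$ and over every $F$-finite residue field. Such a ring has FFRT exactly when it has a finite regular cover and the Galois representations on its quasi-\'etale covers are direct sums of finite modules. The second condition can be tested on one finite-dimensional representation, and it fails for certain wild quotient singularities. Over finite residue fields we also remove the hypothesis of normality.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an $F$-finite complete local or graded ring of characteristic $p>0$. Following Smith and Van den Bergh \cite{SVdB}, one says that $R$ has \emph{finite $F$-representation type} (FFRT) if the $R$-modules $R^{1/p^e}$, $e\ge0$, are all built from finitely many indecomposable ones. Examples are Cohen--Macaulay rings of finite Cohen--Macaulay type, graded direct summands of polynomial rings \cite{SVdB}, and the hypersurfaces $z^p=f(x,y)$ \cite{Sh}.

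Hara and Ohkawa \cite{HO} studied the two-dimensional normal graded rings $R(C,D)$ over an algebraically closed field. They showed that FFRT forces $C\cong\PP^1$ and holds in the log terminal case. Their main theorem says that it fails in the remaining cases, provided that $p$ divides no denominator of the $\mathbb Q$-divisor $D$. In higher dimension, Mallory \cite{Ma} ruled out FFRT for many cones over non-Fano varieties. Hashimoto and Singh \cite{HS} found a three-dimensional ring of invariants over $\overline{\mathbb F_3(t)}$ without FFRT, using a representation with infinitely many Frobenius twists.

We take up the problem of \cite{HO} with no grading and no condition on the characteristic or the residue field.

\begin{question}
Which normal surface singularities have FFRT?
\end{question}

A complex normal surface singularity has finite Cohen--Macaulay type exactly when it is a quotient singularity \cite{He,Au,Es}. This suggests looking at singularities with a finite regular cover, a class considered in characteristic $p$ by Artin \cite{Ar}. It turns out that there is exactly one further obstruction. By a \emph{cover} of $R$ we mean a module-finite extension which is a normal domain. It is \emph{quasi-\'etale} if it is \'etale over the punctured spectrum.

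\begin{mainthm}[see Theorem \ref{main}]
A two-dimensional $F$-finite complete normal local domain $R$ has FFRT if and only if both of the following hold.
\begin{enumerate}
\item[(R)] $R$ has a regular cover.
\item[(F)] For every Galois quasi-\'etale cover $T$ of $R$, with group $G$, the additive group of $T$ is a direct sum of finite $G$-stable subgroups.
\end{enumerate}
\end{mainthm}

Given (R), condition (F) concerns a single finite-dimensional representation. Suppose for instance that the residue field $k$ is algebraically closed. Then (R) makes the local fundamental group $G$ finite. Let $T$ be the universal cover and let $a,b$ be parameters of $R$ in the ideal $\Tr(T)$. Then
\[
R\text{ has FFRT}\iff\text{the $kG$-module $T/(a,b)T$ is defined over a finite field.}
\]
Condition (F) cannot be omitted. Over every $F$-finite field that is not algebraic over $\Fp$, we give two actions of $(\mathbb Z/p)^2$ on $k[[u,v]]$, free off the origin, such that one quotient has FFRT and the other does not (Example \ref{wild}). For graded rings over an algebraically closed field the criterion becomes a numerical one, which contains the main theorem of \cite{HO} and settles the characteristics excluded there (Corollary \ref{graded}).

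When the residue field is finite we can also dispense with normality.

\begin{mainthm}[= Theorem \ref{main2}]
Let $R$ be a reduced equidimensional complete local ring of dimension two and characteristic $p$, with finite residue field. Then $R$ has FFRT if and only if $R_\p$ has FFRT for all primes $\p$ of height one and each local factor of the normalization of $R$ has a regular cover.
\end{mainthm}

Here is an outline of the proof of the first theorem. Let $P$ be the sum of the indecomposable modules that occur in $R^{1/p^e}$ with positive density, the $F$-contributors of Yao \cite{Ya}. We show that $P$ absorbs tensor products, as the regular representation of a finite group does. In the spirit of Nori's theory of finite bundles \cite{No} we pass to the frame bundle of $P$, and we obtain a regular cover as a slice of its affine hull. Conversely, under (R), we show that the non-trivial part of $R^{1/p^e}$ is controlled by the Frobenius push-forwards of one finite-dimensional representation of $G$. We determine when these have finitely many summands by means of Crawley-Boevey's theory of endofinite modules \cite{CB}.

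Section 2 collects preliminaries, and Section 3 treats finite-dimensional representations. The regular cover is constructed in Section 4. In Section 5 we prove that (F) is necessary, and sufficient in the presence of (R). Section 6 deals with non-normal rings. Section 7 contains the main theorems, their consequences and the examples.

\section{Preliminaries}

Ground rings and fields are Noetherian, $F$-finite and of characteristic $p>0$. We write $q=p^e$, and $\ell$ denotes length.

\subsection{Finite $F$-representation type}
Let $\add M$ be the class of direct summands of finite direct sums of copies of $M$.

\begin{definition}
A finitely generated module $N$ has \emph{FFRT} if there is a finitely generated module $M$ with $F^e_*N\in\add M$ for all $e\ge0$.
\end{definition}

It suffices to check this for $e\gg0$, and the property passes to localizations and completions. When the Krull--Schmidt theorem holds, it means that the $F^e_*N$ have finitely many indecomposable summands in all. We use the same definition for modules with an additional structure, such as a group action, which $F_*$ leaves unchanged.

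\subsection{Reflexive modules}
Until the end of Section 5, $(R,\m,k)$ is a two-dimensional complete normal local domain with punctured spectrum $U$. We fix a coefficient field $k\subset R$. The rank of $F^e_*R$ is $\rho_e=q^2[k:k^q]$.

Reflexive modules are the same as maximal Cohen--Macaulay modules, and we identify them with vector bundles on $U$. For such modules put
\[
E\bt N=\Gamma(U,E\otimes N),\qquad E^{[q]}=\Gamma(U,F^{e*}E).
\]
The projection formula reads $E\bt F^e_*N\cong F^e_*(E^{[q]}\bt N)$. For a cover $S$ we write $U_S$ for its punctured spectrum and $E_S=E\bt S$. If $S$ is regular, then all reflexive $S$-modules are free.

The next lemma is the usual application of the Noether different; cf.\ \cite[Chapter 6]{Yo}.

\begin{lemma}\label{different}
There are $0\ne c\in\m$ and $d_0\ge1$ such that $c\cdot\id_E$ factors through $R^{d_0\rk E}$ for every reflexive module $E$.
\end{lemma}

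\begin{proof}
By the Cohen--Gabber theorem \cite[Theorem 1.1]{KS}, $R$ is finite and generically separable, say of degree $d_0$, over a power series subring $A$. Choose a non-zero non-unit $c\in A$ such that $c$ times the separability idempotent of the extension of fraction fields is an element $\sum x_i\otimes y_i$ of $R\otimes_AR$. The map $E\to R\otimes_AE$, $z\mapsto\sum x_i\otimes y_iz$, is $R$-linear, and its composite with multiplication is $c\cdot\id_E$. Finally, $E$ is $A$-free of rank $d_0\rk E$.
\end{proof}

\subsection{Syzygies}
Let $\Lambda$ be a module-finite algebra over a complete local ring, and let $\Omega$ denote the kernel of a projective cover. The following is a variant of a well-known splitting; cf.\ \cite{HP}.

\begin{lemma}\label{koszul}
Let $\alpha,\beta$ be commuting endomorphisms of a finitely generated $\Lambda$-module $Q$, each factoring through a projective module. Suppose that $\alpha$ is injective on $Q$ and $\beta$ is injective on $Q/\alpha Q$. Then
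$Q\in\add\bigl(\Lambda\oplus\Omega^2(Q/(\alpha,\beta^2)Q)\bigr)$.
\end{lemma}

\begin{proof}
If an injection $f\colon X\to X'$ lifts to the projective cover of $X'$, then the preimage of $f(X)$ in that cover is $X\oplus\Omega X'$. Hence $X\in\add(\Lambda\oplus\Omega\coker f)$. Put $Q_1=Q/\alpha Q$ and $Q_2=Q_1/\beta^2Q_1$. Taking $f=\alpha$ gives $Q\in\add(\Lambda\oplus\Omega Q_1)$.

In the exact sequence $\Ext^1(Q,-)\to\Ext^2(Q_1,-)\to\Ext^2(Q,-)$ the outer terms are killed by $\beta$. Thus $\beta^2$ kills $\Ext^2(Q_1,-)=\Ext^1(\Omega Q_1,-)$. The horseshoe lemma for $0\to Q_1\xrightarrow{\beta^2}Q_1\to Q_2\to0$ therefore gives an injection with source $\Omega Q_1$ and cokernel $\Omega Q_2$ which induces zero on $\Ext^1$. It lifts to the projective cover of its target, so $\Omega Q_1\in\add(\Lambda\oplus\Omega^2Q_2)$.
\end{proof}

\section{Frobenius summands of finite-dimensional representations}

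\subsection{Representations of finite algebras}
Let $A$ be a finite-dimensional $\Fp$-algebra, not necessarily commutative. An $A$-module is \emph{pure-projective} if it is a direct sum of modules of finite cardinality, which we call finite modules. Tensor products with finite modules are taken over $\Fp$. We use two known results.
\begin{itemize}
\item A direct summand of a pure-projective $A$-module is pure-projective. This is a case of the Crawley--J\'onsson--Warfield theorem \cite[26.5]{AF}.
\item A module of finite length over its endomorphism ring is a direct sum of modules with local endomorphism rings \cite[Section 4]{CB}.
\end{itemize}

\begin{proposition}\label{linear}
Let $K$ be an $F$-finite field and $V$ a finite-dimensional $K\otimes A$-module. The following are equivalent.
\begin{enumerate}
\item[$(1)$] $V$ has FFRT as a $K\otimes A$-module.
\item[$(2)$] $V$ is pure-projective as an $A$-module.
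\item[$(3)$] $V\in\add(K\otimes X)$ for some finite $A$-module $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(3)\Rightarrow(1)$. The module $F^e_*(K\otimes X)$ is a sum of copies of $K\otimes X$.

$(1)\Rightarrow(2)$. Let $Z$ be the sum of the distinct indecomposable summands of the $F^e_*V$. It suffices to show that $Z$ is pure-projective. The ring $\mathcal E=\End_A(Z)$ contains $K$, so $Z$ has finite length over $\mathcal E$. Since $F_*Z\in\add Z$, there are $\alpha_i,\beta_i\in\mathcal E$ with
\[
\textstyle\sum_i\beta_i\alpha_i=1,\qquad\beta_i\lambda=\lambda^p\beta_i\quad(\lambda\in K).
\]

Let $Y$ be a composition factor of the $\mathcal E$-module $Z$. We claim that the division ring $\Delta=\End_{\mathcal E}(Y)$ is finite. An element $\theta\in\Delta$ is a $K$-linear operator on $Y$. Let $f\in K[t]$ be its minimal polynomial, and let $f^{(p)}$ be obtained by raising the coefficients to the $p$-th power. Then
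\[
\textstyle f^{(p)}(\theta)=\sum_if^{(p)}(\theta)\beta_i\alpha_i=\sum_i\beta_if(\theta)\alpha_i=0.
\]
Hence $f^{(p)}=f$, that is, $f\in\Fp[t]$. So $\Fp[\theta]$ is a field of degree at most $z=\dim_KZ$, and all elements of $\Delta$ satisfy $\theta^{p^{z!}}=\theta$. By Jacobson's commutativity theorem $\Delta$ is a field, and the claim follows.

Now $Z$ is a direct sum of $A$-modules $\varepsilon Z$, where $\varepsilon\in\mathcal E$ is idempotent and $\varepsilon\mathcal E\varepsilon$ is local. Suppose that $x,y\in\varepsilon Y$ are linearly independent over $\Delta$. The density theorem gives $h\in\varepsilon\mathcal E\varepsilon$ with $hx=x$ and $hy=0$. Then neither $h$ nor $\varepsilon-h$ is a unit, which is impossible. Thus $\varepsilon Y$ is finite for every composition factor $Y$, and so $\varepsilon Z$ is finite.

$(2)\Rightarrow(3)$. We may assume that $V$ is indecomposable over $K\otimes A$. Let $X\neq0$ be a finite $A$-summand with projection $\pi\colon V\to X$, and let $\iota\colon K\otimes X\to V$ extend the inclusion. The map
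\[
V\to\Hom_{\Fp}(K,X)=\Hom_{\Fp}(K,\Fp)\otimes X,\qquad v\mapsto(\lambda\mapsto\pi(\lambda v))
\]
is $K\otimes A$-linear. Expanding it in a $K$-basis $(\chi_j)$ of $\Hom_{\Fp}(K,\Fp)$ and evaluating at $1$, we get a finite sum $\pi=\sum_j(\chi_j\otimes1)\pi_j$ with $K\otimes A$-linear maps $\pi_j\colon V\to K\otimes X$. As $\pi|_X=\id_X$, some $\pi_j\iota$ lies outside $K\otimes\rad\End_A(X)$. Since $\Fp$ is perfect, this ideal is the radical of $\End_{K\otimes A}(K\otimes X)$. Hence $V$ and $K\otimes X$ have a common non-zero summand, which must be $V$.
\end{proof}

If $K$ is algebraically closed, then (3) says that $V$ is defined over a finite subfield of $K$. If $K$ is algebraic over $\Fp$, then (3) always holds.

\subsection{Representations on quasi-\'etale covers}
Let $T$ be a Galois quasi-\'etale cover of $R$ with group $G$. The ideal $\Tr(T)\subset R$ contains a power of $\m$. For $kG$-modules of any dimension, write $Y\sim Y'$ if they become isomorphic after adding free modules. If both are finite-dimensional, then by the Krull--Schmidt--Azumaya theorem they have the same non-projective indecomposable summands. Put $\Sigma=\Fp G/\Fp\sum_{g}g$.

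\begin{lemma}\label{stable}
Let $N$ be a reflexive $R$-module and $a,b\in\Tr(T)$ a system of parameters. Then
\[
N_T/(a,b)N_T\sim N_T\otimes(\Fp\oplus\Sigma)^{\otimes2}.
\]
In particular, $N_T$ is pure-projective over $\Fp G$ if and only if $N_T/(a,b)N_T$ is.
\end{lemma}

\begin{proof}
Let $Y$ be a $T$-module with a semilinear $G$-action, on which $a=\Tr(t)$ is injective. Let $Z$ be the pushout of $a\colon Y\to Y$ and the embedding $y\mapsto y\otimes\sum_gg$ of $Y$ in the free module $Y\otimes\Fp G$. We get exact sequences
\[
0\to Y\otimes\Fp G\to Z\to Y/aY\to0,\qquad0\to Y\to Z\to Y\otimes\Sigma\to0.
\]
The first splits because free $kG$-modules are injective. The second splits because $a$ extends to the equivariant map $y\otimes g\mapsto g(t)y$. Thus $Y/aY\sim Y\otimes(\Fp\oplus\Sigma)$. Apply this to $a$ on $N_T$, and then to $b$ on $N_T/aN_T$.
\end{proof}

\section{Regular covers via frame bundles}

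This section is devoted to the following result.

\begin{theorem}\label{cover}
If a non-zero reflexive $R$-module $N$ has FFRT, then $R$ has a regular cover.
\end{theorem}

\subsection{Summands of positive density}
For an indecomposable reflexive module $M$, let $h_M(X)$ be the quotient of $\Hom_R(M,X)$ by the submodule of maps that are not split injective. This is an additive functor to $k$-vector spaces, and $\dim h_M(X)$ is a fixed positive multiple of the multiplicity $\mu_M(X)$ of $M$ as a summand of $X$. A map of reflexive modules is split surjective if every $h_M$ takes it to a surjection, since it then has a right inverse modulo the radical.

For $0\ne z\in\m$ there is a constant $C=C(M,z)$ such that
\begin{equation}\label{estimate}
\dim\coker h_M\bigl(F^e_*(z\cdot\id_L)\bigr)\le C\rk(L)\,\rho_e/q
\end{equation}
for all $e$ and all reflexive $L$. Indeed, extend $z$ to a system of parameters $z,w$. We have $\Hom(M,F^e_*L)=F^e_*H$, where $H=\Hom(M^{[q]},L)$ is reflexive. The cokernel is a quotient of $F^e_*(H/(z,w^q)H)$, which has length $[k:k^q]\rk(M)\rk(L)\,q\,\ell(R/(z,w))$.

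Call $M$ a \emph{contributor} if $\limsup_e\mu_M(F^e_*N)/\rho_e>0$. Since $N$ has FFRT, the set of contributors is finite and non-empty. Let $P$ be their direct sum and $n=\rk P$.

\begin{lemma}\label{absorb}
We have $E\bt P\in\add P$ for every reflexive module $E$.
\end{lemma}

\begin{proof}
Let $M$ be a contributor and $M'$ an indecomposable summand of $E\bt M$. By Lemma \ref{different}, multiplication by $c$ on $E^{[q]}\bt N$ factors through $N^{d_0\rk E}$. The projection formula and \eqref{estimate} give
\[
\mu_M(F^e_*N)\le\dim h_{M'}\bigl(F^e_*(E^{[q]}\bt N)\bigr)\le d_0\rk(E)\dim h_{M'}(F^e_*N)+O(\rho_e/q).
\]
So $M'$ is a contributor.
\end{proof}

Let $V$ be a finite-dimensional representation of the algebraic group $\GL_n$ over $\Fp$. For $E$ reflexive of rank $n$, let $V(E)$ be the associated bundle on $U$. Note that $V(E)^{[q]}=V(E^{[q]})$.

\begin{lemma}\label{exact}
For every surjection $\phi\colon V\to V'$ of representations, the induced map $V(P)\bt P\to V'(P)\bt P$ is split surjective.
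\end{lemma}

\begin{proof}
Choose a linear section $s$ of $\phi$. The entries of $V(g)\,s\,V'(g)^{-1}$ are polynomials in the entries of $g$ and $g^{-1}$. Let $q'$ be a power of $p$ bounding their degrees.

Let $E$ be any reflexive module of rank $n$. Factor $c\cdot\id_E$ through a free module and apply the Cauchy--Binet formula. This gives maps $\alpha_j\colon E\to R^n$ and $\beta_j\colon R^n\to E$ with $c^n=\sum_j\delta_j$, where $\delta_j=\det(\alpha_j\beta_j)\neq0$. Both $\beta_j$ and $\delta_j\beta_j^{-1}$ are regular on $U$. Hence so is
\[
\textstyle\sum_j\delta_j^{q'}\,V(\beta_j)\,s\,V'(\beta_j)^{-1}\colon V'(E)\to V(E).
\]
Its composite with $\phi(E)$ is multiplication by $c^{nq'}$, an element independent of $E$.

Take $E=P^{[q]}$. By \eqref{estimate}, the cokernel of $h_{M'}(\phi(P)\bt F^e_*N)$ has dimension $O(\rho_e/q)$ for each $M'$. It contains $\mu_M(F^e_*N)$ copies of the cokernel of $h_{M'}(\phi(P)\bt M)$. The latter therefore vanishes when $M$ is a contributor.
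\end{proof}

\subsection{The frame bundle}
Let $\pi\colon\mathcal F\to U$ be the frame bundle of $P$, a $\GL_n$-torsor, and put $W=\Gamma(\mathcal F,\OO_{\mathcal F})$. Let $V_d\subset\Fp[\GL_n]$ be spanned by the products of at most $d$ entries of $g$ and $g^{-1}$. Then $W$ is the increasing union of the reflexive modules $W_d=V_d(P)$.

\begin{lemma}\label{fg}
The $R$-algebra $W$ is finitely generated, and $\m W\ne W$.
\end{lemma}

\begin{proof}
By Lemma \ref{exact}, the multiplication map $P\bt W_3\bt W_d\to P\bt W_{d+3}$ is surjective. By Lemma \ref{absorb}, the identity of $P\bt W_3$ is a sum $\sum_j\phi_j\psi_j$ with $\psi_j\colon P\bt W_3\to P$ and $\phi_j\colon P\to P\bt W_3$. Regard $\phi_j$ as an endomorphism of $\pi^*P$. Then every element of $P\bt W_{d+3}$ has the form $\sum_j\phi_j(u_j)$ with $u_j\in P\bt W_d$.

In the tautological frame $e_1,\dots,e_n$ of $\pi^*P$, the matrix of $\phi_j$ has entries in $W_5$, and the coordinates of $u_j$ lie in $W_{d+1}$. For $w\in W_{d+2}$ we have $we_1\in P\bt W_{d+3}$. Comparing first coordinates gives $W_{d+2}\subset W_5\cdot W_{d+1}$. So $W_5$ generates $W$.

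Apply Lemma \ref{exact} to $V_d^\vee\to V_0^\vee$ and dualize. We find that the map $P^\vee\to W_d\bt P^\vee$, $x\mapsto1\otimes x$, is split injective. By Nakayama's lemma, $1\notin\m W_d$ for all $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
For $E$ reflexive, the $W$-module $\Gamma(\mathcal F,\pi^*E)$ is projective. Indeed, $\pi^*P$ is trivial, so $(\pi^*E)^n\cong\pi^*(E\bt P)\in\add\OO_{\mathcal F}$ by Lemma \ref{absorb}.

Let $\q$ be a minimal prime of $\m W$. As $\GL_n$ is smooth and geometrically connected, $\q$ is $\GL_n$-stable. So $\q$ is generated by a finite-dimensional subrepresentation $V$. The kernel of $V\otimes\OO_{\mathcal F}\twoheadrightarrow\OO_{\mathcal F}$ is an equivariant vector bundle, hence of the form $\pi^*E$. Taking sections gives a projective resolution
\[
0\to\Gamma(\mathcal F,\pi^*E)\to V\otimes W\to\q\to0.
\]
Thus $W_\q$ is regular. Since $W$ is excellent and $W/\q$ is of finite type over $k$, there is a maximal ideal $\n\supset\q$ such that $W_\n$ is regular. Its residue field is finite over $k$.

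A system of parameters $a,b$ of $R$ is a regular sequence on each $W_d$, hence on $W_\n$. By prime avoidance, choose part $x_1,\dots,x_s$ of a regular system of parameters of $W_\n$ which is a system of parameters modulo $(a,b)$. The completion $S$ of $W_\n/(x_1,\dots,x_s)$ is regular of dimension two, and $S/\m S$ has finite length over $R$. Hence $R\to S$ is finite. It is injective because $\dim S=2$.
\end{proof}

\section{FFRT property via quasi-\'etale covers}

Let $N$ be a reflexive $R$-module.

\subsection{Necessity of condition (F)}

\begin{proposition}\label{necessary}
If $N$ has FFRT, then $N_T$ is pure-projective over $\Fp G$ for every Galois quasi-\'etale cover $T$ with group $G$.
\end{proposition}

\begin{proof}
Take $M$ reflexive with $F^e_*N\in\add M$ for all $e$, and parameters $a,b\in\Tr(T)$. Since $U_T\to U$ is \'etale, $(F^e_*N)_T\cong F^e_*(N_T)$ equivariantly. Reducing modulo $(a,b)$, we get
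\[
F^e_*\bigl(N_T/(a^q,b^q)N_T\bigr)\in\add\bigl(M_T/(a,b)M_T\bigr)
\]
as $kG$-modules. By Lemma \ref{stable}, $N_T/(a^q,b^q)N_T\sim N_T/(a,b)N_T$, and $F^e_*$ preserves the relation $\sim$. So the $kG$-module $N_T/(a,b)N_T$ has FFRT. Now use Proposition \ref{linear} and Lemma \ref{stable}.
\end{proof}

\subsection{Trivialization of reflexive modules}
The next lemma is a local and uniform analogue of the results of \cite{BdS,AM} on bundles trivialized by a finite morphism.

\begin{lemma}\label{trivial}
Let $S$ be a regular cover of $R$. There are a quasi-\'etale cover $R_1\subset S$ of $R$ and $q_0=p^{e_0}$ such that $E^{[q_0]}$ is free for every reflexive $R_1$-module $E$.
\end{lemma}

\begin{proof}
The map $U_S\to U$ is finite and flat. The ring $\Pi=S\bt S$ of functions on $U_S\times_UU_S$ is finite and free over $S$ through either factor. Let $\Pi^0$ be the local factor of $\Pi$ through which the multiplication $\Pi\to S$ factors. It defines an open and closed subscheme $\mathcal G\subset U_S\times_UU_S$, which is symmetric and contains the diagonal.

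Both maps $S\to\Pi^0$ are isomorphisms on residue fields, so $\Pi^0\otimes_S\Pi^0$ is local. It has depth two, so its punctured spectrum $\mathcal G\times_{U_S}\mathcal G$ is connected. Hence $\mathcal G$ is closed under composition, and it is a finite flat equivalence relation. By \cite[V, 4.1]{SGA}, applied over affine open subsets of $U$, there is a finite flat quotient $U_S\to U_1$ with $U_S\times_{U_1}U_S=\mathcal G$. The scheme $U_1$ is integral and finite over $U$, hence flat over $U$. Its diagonal is open by flat descent, so $U_1\to U$ is \'etale. Put $R_1=\Gamma(U_1,\OO)$. In the rest of the proof, tensor products are over $R_1$.

The inclusion $R_1\to S$ splits at each non-maximal prime. So there are parameters $a,b$ of $R_1$ and $R_1$-linear maps $\tau_a,\tau_b\colon S\to R_1$ with $\tau_a(1)=a$ and $\tau_b(1)=b$. Choose $q_0$ with $\m_{\Pi^0}^{[q_0]}\subset(a^2,b^2)\Pi^0$.

Let $(x_i)$ be a basis of $E_S$. Its two pull-backs to $\mathcal G$ differ by a matrix over $\Pi^0$ which is the identity on the diagonal. Frobenius pull-back raises the entries of this matrix to the $p$-th power. After replacing $E$ by $E^{[q_0]}$ we may therefore assume that
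\[
p_2^*x_i\equiv p_1^*x_i\pmod{(a^2,b^2)(E\bt S\bt S)}.
\]
Apply $\tau_a$ to the last factor. The left side becomes an element $y_i\in E$, and $y_i\equiv ax_i$ modulo $(a^2,b^2)E_S$. In particular $y_i\in(a,b^2)E_S$. Applying $\tau_b$ gives $by_i\in(a,b^2)E$, and so $y_i=az_i+bu_i$ with $z_i,u_i\in E$. Then $a(z_i-x_i)\in(a^2,b)E_S$, whence $z_i-x_i\in(a,b)E_S$. Thus $(z_i)$ is a basis of $E_S$. By faithful flatness it is a basis of $E$ on $U_1$, so $E$ is free.
\end{proof}

\subsection{Sufficiency of conditions (R) and (F)}
Call a Galois quasi-\'etale cover $T$ \emph{large} if, for some regular cover $S$, every quasi-\'etale cover contained in $S$ embeds in $T$. If $R$ has a regular cover $S$, then a large cover exists: take the Galois closure of the largest quasi-\'etale cover inside $S$.

\begin{proposition}\label{sufficient}
Let $T$ be a large cover with group $G$. If $N_T$ is pure-projective over $\Fp G$, then $N$ has FFRT.
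\end{proposition}

\begin{proof}
Let $q_0$ be as in Lemma \ref{trivial} and put $B=T^{1/q_0}$. Then $E_B$ is $B$-free for every reflexive $R$-module $E$. The normalized compositum of $T$ and a regular cover is regular, by purity of the branch locus. So we may choose a regular cover $S\supset T$. Put
\[
\Lambda=\End_R(S),\qquad H=\Hom_R(S,B)=(S^\vee)_B.
\]
The free $B$-module $H$ carries a semilinear action of $G$ and a commuting right action of $\Lambda$. Fix parameters $a,b\in\Tr(T)$, and put $\overline N=N_T/(a,b^2)N_T$.

\smallskip\noindent\emph{Step 1. The modules $F^e_*\overline N$, $e\ge e_0$, lie in $\add Z$ for one finitely generated module $Z$ over the skew group ring $B*G$.}

For $e_1\gg0$ the module $V=F^{e_1}_*\overline N$ is a vector space over the residue field $K$ of $T$, with a semilinear $G$-action. Under the isomorphism $B\cong T$ given by $q_0$-th powers, $F^e_*\overline N$ corresponds to $F^{e-e_0-e_1}_*V$ for $e\ge e_0+e_1$. So it suffices to show that $V$ has FFRT over $K*G$.

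By Lemma \ref{stable}, $V$ is pure-projective over $\Fp G$. Put $K_0=K^G$. Proposition \ref{linear} gives $V\in\add(K_0\otimes X)$ over $K_0G$, with $X$ finite. The separability idempotent of $K/K_0$ is $G$-invariant, so $V$ is a $K*G$-summand of $K\otimes_{K_0}V$. Hence $V\in\add(K\otimes X)$. Finally $F^e_*K\cong K\otimes_{K_0}F^e_*K_0$, so $F^e_*(K\otimes X)$ is a sum of copies of $K\otimes X$.

\smallskip\noindent\emph{Step 2. An exact functor from $B*G$-modules to $\Lambda$-modules.}

Put $\Phi(Y)=(H\otimes_BY)^G$. Since $T\bt T=\prod_GT$, we have
\[
\textstyle H=\bigoplus_{g\in G}H_g,\qquad H_g=\{f\in H\mid f(ts)=g(t)f(s)\text{ for }t\in T,\ s\in S\}.
\]
The group $G$ permutes these $B$-summands simply transitively. Thus $\Phi(Y)\cong H_1\otimes_BY$ as an abelian group, and $\Phi$ is exact.

If $Y$ is a reflexive $B$-module, then $H\otimes_BY\to\Hom_R(S,Y)$ is an isomorphism, because both sides are reflexive and agree on $U$. The left side is a sum of copies of $Y$. The right side is a reflexive, hence free, $S$-module. Therefore
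\begin{equation}\label{addS}
Y\in\add S\quad\text{as an $R$-module}.
\end{equation}
If $Y$ also has a semilinear $G$-action, the same isomorphism gives $\Phi(Y)=\Hom_R(S,Y^G)$.

\smallskip\noindent\emph{Step 3. Conclusion.}

For $e\ge e_0$ put $Q_e=\Phi(F^e_*N_T)=\Hom_R(S,F^e_*N)$. Let $\alpha,\beta$ be its endomorphisms induced by $F^e_*(a\cdot\id_N)$ and $F^e_*(b\cdot\id_N)$. If $a=\Tr(t)$, then $a\cdot\id_N$ is the composite $N\xrightarrow{t}N_T\xrightarrow{\Tr}N$. By \eqref{addS} for $Y=F^e_*N_T$, the map $\alpha$ factors through a projective $\Lambda$-module. The same holds for $\beta$. Since $\Phi$ is exact, $\alpha,\beta$ is a regular sequence on $Q_e$, and
\[
Q_e/(\alpha,\beta^2)Q_e=\Phi(F^e_*\overline N)\in\add\Phi(Z).
\]
Lemma \ref{koszul} gives $Q_e\in\add(\Lambda\oplus\Omega^2\Phi(Z))$ for all $e\ge e_0$. As $S$ is a non-zero vector bundle on $U$, the additive functor $(-\otimes_\Lambda S)^{\vee\vee}$ takes $Q_e$ to $F^e_*N$. Hence $N$ has FFRT.
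\end{proof}

\section{Frobenius summands of non-normal rings}

In this section $(R,\m,k)$ is a reduced equidimensional complete local ring of dimension two, with punctured spectrum $U$ and normalization $\overline R$.

\begin{lemma}\label{nn1}
If $R$ has FFRT, then each local factor of $\overline R$ has a regular cover.
\end{lemma}

\begin{proof}
The ideals $I_e=\{x\in R\mid y^qx\in R\text{ for all }y\in\overline R\}$ increase with $e$ and contain the conductor. Suppose that $I_e=I$ for $e\ge e_0$. Evaluation at $1$ identifies $\Hom_R(\overline R,F^e_*R)$ with $F^e_*I_e$. So the faithful torsion-free $\overline R$-module $F^{e_0}_*I$ has FFRT. So does its reflexive hull over each factor of $\overline R$, and Theorem \ref{cover} applies.
\end{proof}

From now on suppose that each factor of $\overline R$ has a regular cover, and let $S$ be the product of these covers. Note that $F_*S\in\add S$.

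\begin{lemma}\label{model}
Let $\p$ be a singular prime of height one such that $R_\p$ has FFRT. There is a maximal Cohen--Macaulay $R$-module $M$ such that $F_*M\in\add(M\oplus S)$ and $F^e_*R_\p\in\add(M_\p\oplus S_\p)$ for $e\gg0$.
\end{lemma}

\begin{proof}
Put $B=\overline R_\p$, $J=\rad B$, $L=B/J$ and $K=R_\p/\p R_\p$. A \emph{pair} $\mathcal V=(V,V')$ is a finitely generated $L$-module $V'$ with a $K$-subspace $V$. Let $\mathcal N(\mathcal V)$ be the preimage of $V$ under a surjection from a finitely generated projective $B$-module onto $V'$. By Schanuel's argument, this $R_\p$-module is well defined up to summands in $\add B$. The construction commutes with direct sums and with $F_*$.

Let $\mathfrak c$ be the conductor of $R_\p$. For $e_0\gg0$, $\mathcal V=F^{e_0}_*(R_\p/\mathfrak c,B/\mathfrak c)$ is a pair, and $\mathcal N(\mathcal V)=F^{e_0}_*R_\p$. Conversely, a torsion-free $R_\p$-module $X$ gives the pair formed by $BX/JX$ and the image of $X$. Computing modulo $J^2$, one sees that this additive functor recovers any pair $\mathcal W$ from $\mathcal N(\mathcal W)$, up to summands of the forms $(0,Y)$ and $(Y,Y)$. Since $R_\p$ has FFRT, so does the pair $\mathcal V=(V,V')$.

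Let $L_s\subset L$ be the largest \'etale $K$-subalgebra, and let $K_1/K$ be a finite Galois extension splitting it. Then $K_1\otimes_KV'=\bigoplus_\sigma V_\sigma$, where $\sigma$ runs over the $K$-algebra maps $L_s\to K_1$. The maps $K_1\otimes_KV\to V_\sigma$ form a representation of a star-shaped quiver over $K_1$. It has FFRT, since separable base change commutes with $F_*$. By Proposition \ref{linear} it is a summand of $K_1\otimes\mathbf X$ for a finite representation $\mathbf X=(X\to X_\sigma)_\sigma$. After splitting off the kernel, we may assume that $X\to\bigoplus X_\sigma$ is injective.

Choose $q_1=p^{e_1}$ with $L^{q_1}\subset L_s$. Each $\sigma$ extends uniquely to $L\to K_1^{1/q_1}$. For a finite extension $K'$ of $K_1^{1/q_1}$ we thus have a pair
\[
\textstyle\mathcal X=(K'\otimes X,\ \bigoplus_\sigma K'\otimes X_\sigma),
\]
where $L$ acts on the $\sigma$-th term through $\sigma$. The pair $F^{e_1}_*\mathcal V$ is a summand of $F^{e_1}_*(K_1\otimes_K\mathcal V)$. In the latter, $y\in L$ acts on $V_\sigma$ by the scalar $\sigma(y^{q_1})\in K_1$, so it is in turn a summand of $\mathcal X$.

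Take $K'$ so large that each map $\overline R\to L\xrightarrow{\sigma}K'$ extends to $S$. The extensions land in the integral closure $O$ of $R/\p$ in $K'$, a discrete valuation ring finite over $R/\p$. They make $\bigoplus_\sigma O\otimes X_\sigma$ an $S$-module. Let $M$ be the preimage of $O\otimes X$ under a surjection $S^r\to\bigoplus_\sigma O\otimes X_\sigma$. As an $R$-module, $S^r/M$ is a sum of copies of $O$, so $M$ has depth two. Since $F_*O$ is $O$-free and $F_*S$ is $S$-projective, Schanuel's argument gives $F_*M\in\add(M\oplus S)$. Finally, $S_\p$ is a faithful projective $B$-module, so $M_\p=\mathcal N(\mathcal X)$. The assertion follows for $e=e_0+e_1$, and then for all larger $e$.
\end{proof}

\begin{proposition}\label{nn2}
If moreover $k$ is finite and $R_\p$ has FFRT for all $\p$ of height one, then $R$ has FFRT.
\end{proposition}

\begin{proof}
Let $M$ be the direct sum of $S$ and the modules given by Lemma \ref{model} at the finitely many singular primes of height one. Then $F_*M\in\add M$. The module $R'=\Gamma(U,\OO)\subset\overline R$ is maximal Cohen--Macaulay. For $e_0\gg0$, the module $N=F^{e_0}_*R'$ lies in $\add M$ locally on $U$. Hence there are parameters $a,b$ such that $a\cdot\id_N$ and $b\cdot\id_N$ factor through $\add M$.

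Put $\Lambda=\End_R(M)$ and $Q_e=\Hom_R(M,F^e_*N)=F^e_*H_e$, where $H_e=\Hom_R(F^{e*}M,N)$. The endomorphisms $\alpha,\beta$ of $Q_e$ induced by $a\cdot\id_N$ and $b\cdot\id_N$ factor through projective $\Lambda$-modules. The module $H_e$ is maximal Cohen--Macaulay, and its ranks at the minimal primes do not depend on $e$. So the length of
\[
Q_e/(\alpha,\beta^2)Q_e=F^e_*\bigl(H_e/(a,b^2)H_e\bigr)
\]
over $R$ does not depend on $e$. As $k$ is finite, there are only finitely many $\Lambda$-modules of this length. By Lemma \ref{koszul}, the $Q_e$ have finitely many indecomposable summands in all. Since $F^e_*N=\Gamma(U,Q_e\otimes_\Lambda M)$, the modules $N$ and $R'$ have FFRT.

Finally, $F^e_*R$ is the kernel of $F^e_*R'\to Y_e=F^e_*(R'/R)$. The modules $Y_e$ have constant finite length, so they fall into finitely many isomorphism classes. Decompose $F^e_*R'$ into indecomposables. If two copies of a summand $X$ map to $Y_e$ in the same way, then after an automorphism one of them maps to zero and splits off the kernel. Since $\Hom_R(X,Y_e)$ is finite, repeating this leaves the kernel of one of finitely many maps. Hence $R$ has FFRT.
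\end{proof}

\section{The FFRT property in dimension two and concluding remarks}

The first main theorem is the case $N=R$ of the following.

\begin{theorem}\label{main}
Let $R$ be a two-dimensional $F$-finite complete normal local domain and $N\ne0$ a reflexive $R$-module. The following are equivalent.
\begin{enumerate}
\item[$(1)$] $N$ has FFRT.
\item[$(2)$] $R$ has a regular cover, and $N_T$ is a direct sum of finite $\Fp G$-modules for every Galois quasi-\'etale cover $T$ with group $G$.
\item[$(3)$] $R$ has a regular cover, and for some large cover $T$ with group $G$ and some parameters $a,b\in\Tr(T)$, the $kG$-module $N_T/(a,b)N_T$ is a summand of $k\otimes X$ for a finite $\Fp G$-module $X$.
\end{enumerate}
The condition in $(3)$ does not depend on the choice of $T$, $a$ and $b$.
\end{theorem}

\begin{proof}
Theorem \ref{cover} and Proposition \ref{necessary} give $(1)\Rightarrow(2)$. By Lemma \ref{stable} and Proposition \ref{linear}, the condition on $T,a,b$ in (3) holds if and only if $N_T$ is pure-projective. Thus (2) implies (3) for every choice, and (3) implies (1) by Proposition \ref{sufficient}.
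\end{proof}

\begin{corollary}\label{closed}
Let $R$ be as above, with $k$ algebraically closed. If $R$ has no regular cover, then it does not have FFRT. If it has one, then $G=\pi_1(U)$ is finite, and $R$ has FFRT if and only if the $kG$-module $T/(a,b)T$ is defined over a finite field. Here $T$ is the universal cover and $a,b\in\Tr(T)$ are any parameters. This last condition holds if $k=\overline{\mathbb F}_p$, or if the Sylow $p$-subgroups of $G$ are cyclic.
\end{corollary}

\begin{proof}
If $S$ is a regular cover, then $U_S$ is simply connected by purity, so every quasi-\'etale cover of $R$ embeds in $S$. Hence $G$ is finite and $T$ is large, and Theorem \ref{main} applies. If the Sylow $p$-subgroups are cyclic, then $kG$ has finitely many indecomposable modules \cite{Hi}, so condition (1) of Proposition \ref{linear} holds.
\end{proof}

\begin{theorem}\label{main2}
Let $R$ be a reduced equidimensional complete local ring of dimension two and characteristic $p$, with finite residue field. Then $R$ has FFRT if and only if $R_\p$ has FFRT for all primes $\p$ of height one and each local factor of the normalization of $R$ has a regular cover.
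\end{theorem}

\begin{proof}
Since FFRT localizes, this follows from Lemma \ref{nn1} and Proposition \ref{nn2}.
\end{proof}

We now return to the setting of \cite{HO}. Let $k$ be algebraically closed, $C$ a smooth projective curve of genus $g$, and $D=\sum_i(s_i/r_i)P_i$ an ample $\mathbb Q$-divisor with coefficients in lowest terms. Put $R(C,D)=\bigoplus_{m\ge0}H^0(C,\OO_C(\lfloor mD\rfloor))$. Let $r_i'$ be the prime-to-$p$ part of $r_i$, and put
\[
\delta'=2g-2+\sum_i\Bigl(1-\frac1{r_i'}\Bigr).
\]

\begin{corollary}\label{graded}
The ring $R=R(C,D)$ has FFRT if and only if $\delta'<0$.
\end{corollary}

\begin{proof}
Suppose that $R$ has FFRT. Then its completion has a regular cover $S$. Consider $\psi\colon U_S\to\Spec R\setminus V(R_+)\to C$. The fiber of the second map over $P_i$ has multiplicity $r_i$ \cite[2.1]{HO}, so $\psi^*P_i$ is divisible by $r_i$. All fibers of $\psi$ are non-empty, so $\psi$ does not extend to $\Spec S$.

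Resolve $\psi$ by as few point blow-ups as possible. The last exceptional curve $E\cong\PP^1$ dominates $C$ and meets the other exceptional curves in at most two points. Near any other point of $E$ over $P_i$, the pull-back of $P_i$ has no exceptional component. So the ramification index of $E\to C$ there is divisible by $r_i$. Removing a power of Frobenius, we get a separable map $\phi\colon\PP^1\to C$, of degree $d$ say, whose ramification indices over each $P_i$ are divisible by $r_i'$, with at most two exceptions in all. Hence $\sum_i\#\phi^{-1}(P_i)<\sum_id/r_i'+2$. Hurwitz's formula gives
\[
-2\ge d(2g-2)+\sum_i\bigl(d-\#\phi^{-1}(P_i)\bigr)>d\delta'-2,
\]
so $\delta'<0$.

Conversely, let $\delta'<0$, so that $g=0$. Choose a power $q_0$ of $p$ such that $q_0D$ has denominators $r_i'$. By \cite[Corollary 3.4 and Theorem 4.2]{HO}, the Veronese subring $R'=R(\PP^1,q_0D)$ has finitely many indecomposable graded reflexive modules up to shift. For $q\ge q_0$ we have $R\subset(R')^{1/q_0}\subset R^{1/q}$, and $R^{1/q}$ is a graded reflexive $(R')^{1/q_0}$-module. So $R$ has FFRT.
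\end{proof}

When $g=0$ and $p$ divides no $r_i$, the first half of this proof recovers \cite[Theorem 7.2]{HO}. The next example shows that, without a grading, neither condition (R) nor the fundamental group decides the FFRT property.

\begin{example}\label{wild}
Let $k$ be an $F$-finite field containing an element $\lambda$ transcendental over $\Fp$. Let $G=\Fp+\Fp\lambda\cong(\mathbb Z/p)^2$. For $n$ prime to $p$, let $g\in G$ act on $S=k[[u,v]]$ by
\[
g(u)=u(1+gu^n)^{-1/n},\qquad g(v)=v(1+gv)^{-1}.
\]
Thus $g$ translates $u^{-n}$ and $v^{-1}$ by $g$. For $g\ne0$ the fixed scheme is defined by $(u^{n+1},v^2)$. So $S$ is a regular quasi-\'etale cover of $R_n=S^G$, and it is large. We claim that \emph{$R_1$ has FFRT, whereas $R_{p^2-1}$ does not}.

Put $t=\prod_gg(v)$. By Vandermonde's determinant, the elements $g(v)=\sum_{i\ge0}(-g)^iv^{i+1}$ form a basis of $vk[[v]]/(v^{p^2+1})$. So they form a basis of $vk[[v]]$ over $k[[t]]$, and of $vS$ over the $G$-stable subring $k[[u,t]]$. Hence $vk[[v]]$ and $vS$ are free $kG$-modules. The same then holds for $xk[[x]]$, where $x=u^n$. For $n=1$ we get $S=k\oplus xk[[x]]\oplus vS$, which is pure-projective. So $R_1$ has FFRT.

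Let $n=p^2-1$. Then $uk[[x]]$ is a $kG$-summand of $k[[u]]=\bigoplus_{j<n}u^jk[[x]]$, hence of $S$. The invariant $\prod_gg(u)$ is $ux$ times a unit of $k[[x]]$. Dividing by it gives
\[
uk[[x]]\cong x^{-1}k[[x]]=V\oplus xk[[x]],\qquad V=kx^{-1}\oplus k.
\]
For $g\ne0$ the operator $g-\id$ induces a bijection $V/V^G\to V^G=k$ which sends $x^{-1}$ to $g$. The ratio of these bijections for $g=\lambda$ and $g=1$ is multiplication by $\lambda$ on $k$. If $X\ne0$ were a finite $\Fp G$-summand of $V$, this ratio would preserve the non-zero finite group $X^G$, and $\lambda$ would be algebraic. So $S$ is not pure-projective, and $R_{p^2-1}$ does not have FFRT.
\end{example}

\begin{remark}
Since imperfect residue fields are allowed, Theorem \ref{main} applies at the points of codimension two of a normal variety. For instance, the formulas above with $n=p^2-1$ define an action on $\Fp[[\lambda,u,v]]$. Its ring of invariants does not have FFRT, because its completed local ring along $u=v=0$ is $R_{p^2-1}$ for $k=\Fp((\lambda))$. So in dimension three a regular cover does not imply FFRT, even over the prime field.
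\end{remark}

For non-normal rings with infinite residue field, we have proved only that the conditions of Theorem \ref{main2} are necessary. Example \ref{wild} shows that they are not sufficient in general.

\begin{question}
What replaces condition {\rm(F)} for a non-normal surface singularity with infinite residue field?
\end{question}

\end{document}
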